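\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\HFK{\widehat{\mathit{HFK}}}
\newcommand\CZ{\operatorname{CZ}}
\newcommand\lk{\operatorname{lk}}
\newcommand\tr{\operatorname{tr}}

\title[Detecting the $(-2,3,2k+1)$ pretzels]{Knot Floer homology and boundary twisting detect the $(-2,3,2k+1)$ pretzels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a genus $g$ L-space knot with fractional Dehn twist coefficient $1/(4g-2)$, the least positive value allowed for a hyperbolic knot, is the $(-2,3,2g-3)$ pretzel. The proof turns the monodromy into a dynamically convex Reeb flow, and then uses a theorem of Hofer, Wysocki, and Zehnder to find a braid axis among its periodic orbits. As applications, we determine the L-space knots that attain Ni's bound on exceptional slopes, and we extend a theorem of Schmalian and Sivek on elliptic surgeries to every genus.
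\end{abstract}

\maketitle

\section{Introduction}

The knot Floer homology of a fibered knot retains information about its monodromy. Baldwin and Vela-Vick showed that the summand just below the top Alexander grading never vanishes for a nontrivial fibered knot \cite{bvv}. Baldwin and Sivek proved the instanton version of this statement, and deduced that Khovanov homology detects the trefoils \cite{bs}. The same summand is related to fixed points of the monodromy \cite{ni-fixed,gs}, and fixed points were the key to detecting the cinquefoils \cite{bhs,frw}.

Up to mirroring, these knots are the L-space knots of genus one and two. The simplest hyperbolic L-space knots are the pretzels
\[P_g=P(-2,3,2g-3),\qquad g\geq 5,\]
where $g$ is the genus. To our knowledge the following is open for every $g$.

\begin{question}\label{q}
Does knot Floer homology detect $P_g$?
\end{question}

We prove that it does after one rational number is added to it. This number is the fractional Dehn twist coefficient $c(K)$ of the monodromy. Gabai showed that if $K$ is a hyperbolic fibered knot of genus $g$ with $c(K)>0$, then $c(K)=1/n$ for an integer $n\leq 4g-2$ \cite{gabai}. Our main theorem describes the extremal case for L-space knots, by which we mean knots with a positive L-space surgery.

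\begin{theorem}\label{thm:main}
An L-space knot $K$ of genus $g\geq1$ has $c(K)=\frac{1}{4g-2}$ if and only if $g\geq 5$ and $K=P_g$.
\end{theorem}

Equivalently, the $P_g$ are the only hyperbolic L-space knots whose invariant foliations have no singularities in the interior of the fiber.

\begin{corollary}\label{cor:detect}
Suppose $\HFK(K)\cong\HFK(P_g)$ as bigraded groups, so that $K$ is fibered. If $c(K)=c(P_g)$ then $K=P_g$.
\end{corollary}

The closest earlier work is that of Schmalian and Sivek \cite{ss}; see also Guo \cite{guo}. Their argument proves the hyperbolic case of Theorem \ref{thm:main} for $g\leq5$. It lists the possible Alexander polynomials, reads off the dilatation, and appeals to a classification of pseudo-Anosov maps with small dilatation. Our argument does not need to know the dilatation, and treats all genera at once.

\subsection{Pretzels and three-armed trees}
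Theorem \ref{thm:main} comes from a result that involves only three coefficients of the Alexander polynomial. For a fibered knot $K$, let $E_K(t)\in\Z[t]$ be the Alexander polynomial normalized to have constant term $1$. For $A,B,C\geq1$, let $K(A,B,C)$ be the closure of the $3$-braid
\[\sigma_1^{A+1}\sigma_2^{B}\sigma_1^{C+1}\sigma_2.\]
It bounds a plumbing of positive Hopf bands along the tree with one trivalent vertex and arms of lengths $A,B,C$.

\begin{theorem}\label{thm:tree}
For a fibered, strongly quasipositive knot $K$ of genus $g\geq1$, the following are equivalent:
\begin{enumerate}
\item $c(K)=\frac1{4g-2}$ and $E_K(t)=1-t+O(t^3)$;
\item $K$ is hyperbolic and is one of the $K(A,B,C)$.
\end{enumerate}
\end{theorem}

The main difficulty is that nothing in (1) visibly bounds the braid index. That bound is supplied by the next theorem, whose proof occupies most of the paper.

\begin{theorem}\label{thm:axis}
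Let $K$ be a hyperbolic, fibered, strongly quasipositive knot of genus $g$ with $c(K)=\frac1{4g-2}$. Suppose its pseudo-Anosov monodromy has no interior points of period $1$ or $2$. Then some closed orbit of period $3$ of the suspension flow is a braid axis for $K$. The resulting $3$-braid is pseudo-Anosov, with fractional Dehn twist coefficient $2$.
\end{theorem}

\subsection{Pretzels and exceptional surgeries}
Ni proved that every exceptional slope $r\neq\infty$ of a hyperbolic L-space knot satisfies $r\leq4g$, and the knots $P_g$ attain this bound \cite{ni-exc}. We show that no other L-space knot does.

\begin{theorem}\label{thm:surgery}
Let $K$ be a hyperbolic L-space knot of genus $g$ which is not one of the pretzels above. Then $c(K)\geq\frac1{4g-4}$. If $r\in\mathbb{Q}$ and $S^3_r(K)$ is not hyperbolic then $r\leq4g-2$, and if it is elliptic then $r\leq 4g-3$.
\end{theorem}

The only $P_g$ with nontrivial elliptic surgeries are $P_5$ and $P_6$ \cite{ij}, and elliptic manifolds are L-spaces \cite{os}. This gives the following, which was proved for $g\leq5$ in \cite{ss}.

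\begin{corollary}
A hyperbolic knot of genus $g$ with an elliptic surgery of rational slope $r>4g-3$ is $P(-2,3,7)$ or $P(-2,3,9)$.
\end{corollary}

\subsection{The proof of Theorem \ref{thm:axis}}
We construct a contact form on $S^3$ whose Reeb flow is the pseudo-Anosov suspension flow outside an invariant solid torus around $K$. Reeb flows modeled on pseudo-Anosov monodromies were studied by Colin and Honda \cite{ch}, who used them to rule out holomorphic planes. Here we use one to produce such a plane.

The hypothesis on $c(K)$ implies that the unstable direction is a nonsingular line field on the knot complement. Compared with a trivialization of the contact structure over $S^3$, this line field makes half a turn along a meridian. Since the meridian generates first homology, an orbit $\gamma$ of period $d$ has Conley--Zehnder index
\begin{equation}\label{eq:cz}\CZ(\gamma)=d.\end{equation}
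We also arrange that all orbits in the solid torus have large index. The absence of periods $1$ and $2$ then says exactly that the form is dynamically convex. By \cite{hwz}, an orbit of index $3$ bounds a disk which is a global surface of section. By \eqref{eq:cz}, the knot $K$ crosses this disk three times.

\subsection{On the twisting hypothesis}
These results fall short of answering Question \ref{q}, because we cannot recover $c(K)$ from knot Floer homology. When the flow has singular orbits, the right side of \eqref{eq:cz} is corrected by the linking numbers of $\gamma$ with those orbits, and we do not know how to control them.

\subsection{Organization}
Section \ref{sec:bg} states the results we quote. Section \ref{sec:per} counts points of period $1$ and $2$. Section \ref{sec:reeb} constructs the contact form and proves Theorem \ref{thm:axis}. Section \ref{sec:proofs} deduces the other results.

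\section{Background}\label{sec:bg}

\subsection{Monodromy and twisting}\label{ss:mon}
Let $K\subset S^3$ be a fibered knot with fiber $F$. Orient the longitude $\lambda$ as $\partial F$, and the meridian $\mu$ so that it links $K$ positively.

Suppose $K$ is hyperbolic, and identify the interior of $F$ with $\widehat F\smallsetminus\{P\}$, where $\widehat F$ is closed. The complement of $K$ carries a flow, positively transverse to the fibers, whose first return map $\varphi$ is pseudo-Anosov. The \emph{period} of a closed orbit is its linking number with $K$. After blowing up $P$ to a circle, the flow extends to the knot exterior. Its closed orbits on the boundary have class $k\lambda+j\mu$ with $j>0$, and
\[c(K)=k/j.\]
The same recipe, applied at the axis, defines the coefficient of a pseudo-Anosov braid.

We have $E_K(t)=\det(1-t\varphi_*)$, where $\varphi_*$ acts on $H_1(F)$. In particular, $\det(1-\varphi_*)=\pm1$.

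A fibered knot is strongly quasipositive if and only if its open book supports the tight contact structure, if and only if $\tau(K)=g(K)$ \cite{hedden}. If such a knot is hyperbolic then $c(K)>0$ \cite{hkm}, and
\begin{equation}\label{eq:gabai}c(K)=1/n,\end{equation}
where $n$ is the number of prongs at $P$ \cite{go,gabai}. Outside the hyperbolic case, $c=0$ for composite knots, and $c=1/pq$ for $(p,q)$-cables, including torus knots \cite{gabai,kr}.

We will use the following theorem of Fried \cite{fried1,fried2}; see \cite{landry} for manifolds with boundary.

\begin{theorem}\label{thm:fried}
Let $M$ be the compact mapping torus of a pseudo-Anosov map whose punctures have been blown up. An integral class in $H^1(M)$ which is positive on every closed orbit, including those in $\partial M$, is dual to a cross section of the suspension flow. The first return map to this section is pseudo-Anosov.
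\end{theorem}

\subsection{L-space knots}
We use only the following property of nontrivial L-space knots:
\begin{itemize}
\item[(L)] $K$ is fibered and strongly quasipositive, $E_K(t)=1-t+O(t^2)$, and each coefficient of the power series $E_K(t)/(1-t)$ is $0$ or $1$.
\end{itemize}
Fiberedness is due to Ghiggini and Ni \cite{ghiggini,ni-fib}, and strong quasipositivity to Hedden \cite{hedden}. The last condition says that the nonzero coefficients of $E_K$ are $\pm1$ and alternate \cite{os}. The coefficient of $t$ was determined by Hedden and Watson \cite{hw}, and also follows from \cite{bvv}.

\begin{remark}
Instanton L-space knots satisfy (L) as well, by \cite{bs-lspace,ly} and the next-to-top nonvanishing theorem of \cite{bs}. Theorem \ref{thm:main} therefore holds for them too.
\end{remark}

\subsection{Reeb flows}
Let $\alpha$ be a contact form on $S^3$ with Reeb field $R$. We identify $\ker\alpha$ with the bundle $\nu=TS^3/\R R$, oriented by $d\alpha$, and fix a trivialization of $\nu$. It is unique up to homotopy.

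For a closed orbit $\gamma$, possibly multiply covered, let $\rho(\gamma)\in\R$ be the rotation number of the linearized flow on $\nu$ in this trivialization. A full turn counts as $1$. This number is unchanged by reparametrizing the flow. Let $\CZ$ denote the generalized Conley--Zehnder index of \cite{hwz}, which is also defined for degenerate orbits. It has these properties:
\begin{itemize}
\item $\CZ(\gamma)\geq3$ if and only if $\rho(\gamma)>1$;
\item $\CZ(\gamma)\geq5$ if $\rho(\gamma)>2$;
\item $\CZ(\gamma)=2\rho(\gamma)$ if $\gamma$ is hyperbolic.
\end{itemize}
The form is \emph{dynamically convex} if every closed orbit has $\CZ\geq3$.

\begin{theorem}[Hofer--Wysocki--Zehnder \cite{hwz}]\label{thm:hwz}
Every dynamically convex contact form for the tight contact structure on $S^3$ has an embedded closed orbit of index $3$ and self-linking number $-1$ which bounds a disk-like global surface of section.
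\end{theorem}

The last condition means that the orbit bounds an embedded disk whose interior is transverse to $R$ and meets every other orbit in both forward and backward time. No nondegeneracy is assumed.

\subsection{Three-braids}\label{ss:braids}
Let $\Delta=\sigma_1\sigma_2\sigma_1$. By Murasugi's normal form \cite{murasugi}, a pseudo-Anosov $3$-braid is conjugate to $\Delta^{2d}w$, where $w$ is a word in $\sigma_1$ and $\sigma_2^{-1}$ containing both letters. Such a word has fractional Dehn twist coefficient $0$, so $\Delta^{2d}w$ has coefficient $d$.

Put $s=-t$. The reduced Burau representation $\mathcal B$ is given by
\[\mathcal B(\sigma_1)=\begin{pmatrix}s&1\\0&1\end{pmatrix},\qquad \mathcal B(\sigma_2^{-1})=\begin{pmatrix}1&0\\1&s^{-1}\end{pmatrix},\]
and it sends $\Delta^2$ to the scalar $t^3$. If $K$ is the closure of $\beta$ then
\begin{equation}\label{eq:burau}(1+t+t^2)E_K(t)=\pm t^k\big(1-\tr\mathcal B(\beta)+\det\mathcal B(\beta)\big)\end{equation}
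for some $k\in\Z$ \cite{birman}.

The pretzel $P_g$ is the closure of $(\sigma_1\sigma_2)^5\sigma_1^{2g-8}$. It is hyperbolic, and it is an L-space knot \cite{os}.

\section{Periodic points}\label{sec:per}

In this section $K$ is a fibered knot of genus $g\geq1$ with $c(K)=1/n$, where
\[n=4g-2.\]

\begin{lemma}\label{lem:nonsing}
The knot $K$ is hyperbolic and $n\geq6$. The invariant foliations of $\varphi$ have $n$ prongs at $P$ and no other singularities.
\end{lemma}

\begin{proof}
Let $F_0$ be the piece of the Nielsen--Thurston decomposition which contains $\partial F$.

Suppose the monodromy is periodic on $F_0$. Since $c(K)>0$, the knot is a $(p,q)$-cable of a knot of genus $g'\geq0$, with $p\geq2$ and $q\geq1$. Then $2g=2pg'+(p-1)(q-1)$, and the equation $pq=4g-2$ becomes
\[(p-2)(q-2)=4-4pg'.\]
For $g'=0$ this has no coprime solutions. For $g'\geq1$ the left side is at least $2-p$, which exceeds the right side.

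So the monodromy is pseudo-Anosov on $F_0$. The number of prongs along $\partial F$ is a multiple of the denominator of $c(K)$, and hence is at least $4g-2$. The Euler--Poincar\'e formula writes $-2\chi(F_0)\leq4g-2$ as a sum of positive terms. These are the number of prongs at each boundary component, and $p-2$ for each interior singularity with $p$ prongs. The term for $\partial F$ must therefore be the only one. Thus $F_0=F$ and there are no interior singularities.

Finally, the only hyperbolic fibered knot of genus one is the figure eight, which has $c=0$. So $g\geq2$.
\end{proof}

The orientability argument in the next lemma appears in \cite{ss}.

\begin{lemma}\label{lem:flat}
The surface $\widehat F\smallsetminus\{P\}$ has a translation structure, with oriented local coordinates $(x,y)$, in which
\[D\varphi=-\begin{pmatrix}e^{\kappa}&0\\0&e^{-\kappa}\end{pmatrix}\]
for some $\kappa>0$. The cone angle at $P$ is $n\pi$.
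\end{lemma}

\begin{proof}
The obstruction to orienting the foliations is a $\varphi$-invariant class in $H^1(F;\Z/2\Z)$. It vanishes because $\det(1-\varphi_*)$ is odd. The flat structure of $\varphi$ is thus a translation structure, and $D\varphi$ has the stated form up to sign. The $n$ horizontal prongs at $P$ point alternately toward and away from $P$. Since $c(K)=1/n$, the map $\varphi$ carries each of them to an adjacent one. The sign is therefore negative.
\end{proof}

\begin{proposition}\label{prop:count}
Suppose $E_K(t)=1-t+e_2t^2+O(t^3)$. Then $\varphi$ has no fixed points in $\widehat F\smallsetminus\{P\}$, and $\varphi^2$ has exactly $-2e_2$ of them. In particular, if $K$ satisfies \emph{(L)} then $e_2=0$.
\end{proposition}

\begin{proof}
Let $N_k$ be the number of fixed points of $\varphi^k$ other than $P$. By Lemma \ref{lem:flat}, each has index $(-1)^{k+1}$. For $k=1,2$ the map $\varphi^k$ rotates the prongs at $P$ nontrivially, so $P$ has index $1$. The Lefschetz formula on $\widehat F$ gives
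\[2-\tr\varphi_*^k=1+(-1)^{k+1}N_k,\qquad k=1,2.\]
We have $\tr\varphi_*=1$ and $\tr\varphi_*^2=1-2e_2$. Hence $N_1=0$ and $N_2=-2e_2$.

The number $e_2$ is also the coefficient of $t^2$ in $E_K(t)/(1-t)$. Under (L) it is nonnegative, and so it is zero.
\end{proof}

\section{A dynamically convex contact form}\label{sec:reeb}

We keep the hypotheses of Section \ref{sec:per}. The aim of this section is the following result, which requires no assumption on periodic points.

\begin{proposition}\label{prop:reeb}
There is a contact form on $S^3$ adapted to the open book of $K$, and an invariant closed solid torus $V$ with core $K$, such that:
\begin{enumerate}
\item on $S^3\smallsetminus\operatorname{int}V$ the Reeb flow is a reparametrization of the blown-up suspension flow of $\varphi$;
\item a closed orbit of period $d$ in $S^3\smallsetminus V$ is hyperbolic, with $\rho=d/2$;
\item every closed orbit in $V$ has $\rho>2$.
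\end{enumerate}
\end{proposition}

\subsection{A collar}
Near $P$, write
\[x=\sqrt{2I}\cos\theta,\qquad y=\sqrt{2I}\sin\theta,\qquad\theta\in\R/n\pi\Z.\]
The area form is $\omega=dx\wedge dy=dI\wedge d\theta$. The longitude $\lambda$ runs in the direction of decreasing $\theta$. Since the boundary orbits have class
\[\delta=\lambda+n\mu,\]
the map $\varphi$ advances the prongs by one step in that direction. Near $P$, it is therefore the composite of the rotation $J(I,\theta)=(I,\theta-\pi)$ with the time-one map of
\[\kappa(x\partial_x-y\partial_y)=\kappa\,(2I\cos2\theta\,\partial_I-\sin2\theta\,\partial_\theta).\]
The right side is smooth across $I=0$. We will cut it off in the region $I<0$. The cutoff creates new periodic orbits, and we make it logarithmically slow so that these orbits rotate very little.

Fix a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,0]$, is positive on $(-\infty,1)$, and vanishes on $[1,\infty)$. For $\epsilon>0$, define
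\[h(I)=\begin{cases}I,&I\geq0,\\ I\,\chi(\epsilon\log|I|),&I<0.\end{cases}\]
This function is smooth. For $I<0$ we have
\[h'=\chi+\epsilon\chi',\qquad hh''=\epsilon\chi\,(\chi'+\epsilon\chi'').\]
Choose $\eta>0$ so small that
\begin{equation}\label{eq:eta}\int_0^\pi\frac{d\zeta}{4\kappa(\eta+|\sin\zeta|)}\geq10.\end{equation}
Then choose $\epsilon$ so small that $|h'|\leq2$ and $|hh''|\leq\eta^2$. Set
\[X=\kappa\,\big(2h(I)\cos2\theta\,\partial_I-h'(I)\sin2\theta\,\partial_\theta\big),\]
and let $X_t$ be its flow. This flow preserves $\omega$, commutes with $J$, and preserves the circle $I=0$.

Let $\Sigma$ be the compact surface formed by attaching the collar
\[\mathcal A=\{-e^{1/\epsilon}-1\leq I\leq0\}\]
to $\widehat F\smallsetminus\{P\}$. Define $\psi:\Sigma\to\Sigma$ to be $J\circ X_1$ on $\mathcal A$ and $\varphi$ elsewhere. It is a smooth area-preserving diffeomorphism, and it equals $J$ near $\partial\Sigma$.

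The map $(z,t)\mapsto(X_t(z),t)$ identifies a neighborhood of the mapping torus of $\psi|_{\mathcal A}$ with a region in the mapping torus of $J$. It takes the suspension flow to the flow of $\partial_t+X$. We call this the \emph{collar model}. In this model, the curves on which $I$ and $\theta$ are constant close up after time $n$. They all have class $\delta$, because those with $I=0$ and $\sin2\theta=0$ are the boundary orbits of the blown-up flow.

\begin{lemma}\label{lem:collar}
A closed orbit of period $d$ in the mapping torus of $\psi|_{\mathcal A}$ has $n\mid d$, and its class is $(d/n)\delta$. Its rotation number relative to the section $\partial_\theta$ of the normal bundle has absolute value at most $d/20$.
\end{lemma}

\begin{proof}
The field $X$ is tangent to the lines $\theta\in\frac\pi2\Z$. Along any of its trajectories, $\theta$ therefore stays in an interval of length $\pi/2$. The orbit closes up only if $\theta(d)-d\pi\equiv\theta(0)$ modulo $n\pi$. This forces $\theta(d)=\theta(0)$ and $n\mid d$, which proves the first claim.

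A solution $(v_I,v_\theta)$ of the linearized equation satisfies
\begin{align*}
\dot v_I&=2\kappa h'\cos2\theta\;v_I-4\kappa h\sin2\theta\;v_\theta,\\
\dot v_\theta&=-\kappa h''\sin2\theta\;v_I-2\kappa h'\cos2\theta\;v_\theta.
\end{align*}
The set $\{h=0\}$ is invariant. On this set the line spanned by $\partial_\theta$ is invariant too, so the relative rotation number is zero.

On any other orbit $h$ never vanishes, and we may put $v=\eta v_I/h$. Since $\frac{d}{dt}h(I)=2\kappa hh'\cos2\theta$, the equations become
\begin{align*}
\dot v&=-4\kappa\eta\sin2\theta\;v_\theta,\\
\dot v_\theta&=-\kappa\,\frac{hh''}{\eta}\sin2\theta\;v-2\kappa h'\cos2\theta\;v_\theta.
\end{align*}
The polar angle $\zeta$ of $(v,v_\theta)$ thus satisfies
\[|\dot\zeta|=\frac{|v\dot v_\theta-v_\theta\dot v|}{v^2+v_\theta^2}\leq4\kappa(\eta+|\sin\zeta|).\]
By \eqref{eq:eta}, each half turn takes time at least $10$. The coordinates $(v,v_\theta)$ come from a frame along the orbit whose second vector is $\partial_\theta$. The bound follows.
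\end{proof}

\subsection{The contact form}
We now apply the standard suspension construction; compare \cite{ch,abhs}. Put $u=-\theta/n\pi\in\R/\Z$, so that $\psi$ is the rotation $u\mapsto u+1/n$ near $\partial\Sigma$.

Choose a primitive $\beta$ of $\omega$ which equals $f\,du$ near $\partial\Sigma$, where $f=\mathrm{const}-n\pi I$. The form $\psi^*\beta-\beta$ is closed and vanishes near $\partial\Sigma$. The map $\psi^*-1$ is invertible on $H^1(\Sigma,\partial\Sigma;\R)\cong H^1(\Sigma;\R)$. After adding to $\beta$ a closed form supported in the interior, we may therefore assume that
\[\psi^*\beta-\beta=dT,\]
where $T$ is a constant $T_0$ near $\partial\Sigma$. Add a constant to $T$ so that $T>0$ everywhere and $nT_0>f$ near $\partial\Sigma$.

The contact form $\alpha=dt+\beta$ descends to
\[(\Sigma\times\R)\big/\big((z,t)\sim(\psi(z),t-T(z))\big).\]
Its Reeb field is $\partial_t$, with first return map $\psi$. Near the boundary, use the coordinates
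\[m=\frac t{T_0}\in\R/\Z,\qquad l=u+\frac t{nT_0}\in\R/\Z,\qquad r=\sqrt{T_0-f/n}.\]
Here $r$ decreases toward the boundary, and
\begin{equation}\label{eq:core}\alpha=n(T_0-r^2)\,dl+r^2\,dm,\qquad R=\frac{\partial_l+n\,\partial_m}{nT_0}.\end{equation}
These formulas extend smoothly over a solid torus whose meridian disks have polar coordinates $(r,2\pi m)$. We attach this solid torus.

The $l$-circle is $\lambda$. The orbits of \eqref{eq:core} have class $\lambda+n[m]$, where $[m]$ is the class of the $m$-circle. In the collar model they have class $\delta=\lambda+n\mu$. Hence $[m]=\mu$. So the closed manifold is $S^3$, the core of the solid torus is $K$, and $\alpha$ is adapted to the open book of $K$.

Let $V$ be the union of the attached solid torus and the mapping torus of $\psi|_{\mathcal A}$. Part (1) of Proposition \ref{prop:reeb} holds by construction.

\subsection{Rotation numbers}
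The horizontal direction $\R\partial_x$ defines a line field $\ell\subset\nu$ on $S^3\smallsetminus V$, which is invariant under the linearized flow. Its winding number in our trivialization of $\nu$ is a homomorphism
\[W_\ell:H_1(S^3\smallsetminus V)=\Z\mu\longrightarrow\tfrac12\Z.\]
The vector $\partial_\theta$ defines a nowhere zero section of $\nu$ on $V'\smallsetminus K$, where $V'$ is a slightly larger solid torus. Its winding number is a homomorphism
\[W_\theta:H_1(V'\smallsetminus K)=\Z\lambda\oplus\Z\mu\longrightarrow\Z.\]

\begin{lemma}\label{lem:wind}
We have $W_\theta(\delta)=n/2$ and $W_\ell(\mu)=1/2$.
\end{lemma}

\begin{proof}
Near $K$, the vector $\partial_\theta$ is a negative multiple of $\partial_l$. By \eqref{eq:core}, its image in $\nu$ is a positive multiple of $\partial_m$. The trivialization extends over a meridian disk, so $W_\theta(\mu)=1$.

Now work in the collar model, on a torus where $I$ is a small positive constant. The flow $X_t$ preserves the horizontal direction, so $\ell$ is still $\R\partial_x$ in this model. The angle from $\ell$ to $\partial_\theta$ is $\theta+\pi/2$. This angle is constant along $\delta$, and it decreases by $n\pi$ along $\lambda$. Therefore
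\[W_\theta(\delta)=W_\ell(\delta),\qquad W_\theta(\lambda)=W_\ell(\lambda)-n/2.\]
Since $\lambda$ is nullhomologous in $S^3\smallsetminus V$, we have $W_\ell(\lambda)=0$. It follows that
\[n\,W_\ell(\mu)=W_\ell(\delta)=W_\theta(\delta)=W_\theta(\lambda)+n\,W_\theta(\mu)=n/2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reeb}]
A closed orbit of period $d$ outside $V$ is hyperbolic by Lemma \ref{lem:flat}, and is homologous to $d\mu$. The linearized flow preserves $\ell$, so $\rho=W_\ell(d\mu)=d/2$. This proves (2).

By Lemmas \ref{lem:collar} and \ref{lem:wind}, an orbit of period $d$ over $\mathcal A$ has $d\geq n\geq6$ and
\[\rho\geq\frac d2-\frac d{20}>2.\]
In the attached solid torus all orbits have the same minimal Reeb period $nT_0$. Those other than $K$ have class $\delta$, and the linearized flow along them preserves $\partial_\theta$. They therefore have $\rho=n/2\geq3$. The same holds for $K$ by continuity. This proves (3).
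\end{proof}

\subsection{The braid axis}

\begin{proof}[Proof of Theorem \ref{thm:axis}]
Let $\alpha$ be the form given by Proposition \ref{prop:reeb}. Its kernel is tight because $K$ is strongly quasipositive. Orbits in $V$ have $\CZ\geq5$. An orbit of period $d$ outside $V$ has $\CZ=d$, and $d\geq3$ by hypothesis. So $\alpha$ is dynamically convex.

Let $\gamma$ and $D$ be the orbit and disk provided by Theorem \ref{thm:hwz}. Since $\CZ(\gamma)=3$, the orbit $\gamma$ lies outside $V$ and has period $3$. The complement of $\gamma$ is the mapping torus of the return map on the interior of $D$. Every other closed orbit is thus a closed braid with axis $\gamma$, and links $\gamma$ positively. In particular, $K$ is a closed braid on $\lk(K,\gamma)=3$ strands.

It remains to compute the twisting of this braid. Along $\gamma$, the line $\ell$ makes $3/2$ turns relative to the trivialization of $\nu$. The trivialization makes $-1$ turns relative to the Seifert framing, because $\gamma$ has self-linking number $-1$. So $\ell$ makes half a turn relative to the Seifert framing.

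Blow up the suspension flow on $S^3\smallsetminus\operatorname{int}V$ along $\gamma$. This gives a pseudo-Anosov suspension flow on the exterior of $K\cup\gamma$. By the last paragraph, its closed orbits on the new boundary torus have class
\[2\lambda_\gamma+\mu_\gamma.\]
The class $\lk(\,\cdot\,,\gamma)$ takes the value $1$ on these orbits. It is also positive on all other closed orbits, since they are Reeb orbits distinct from $\gamma$.

By Theorem \ref{thm:fried}, this class is dual to a cross section with pseudo-Anosov return map. A fibration is determined up to isotopy by its cohomology class, so this section is the thrice-punctured disk, and the return map represents our braid. The braid is therefore pseudo-Anosov. Its boundary orbits at the axis have class $2\lambda_\gamma+\mu_\gamma$, so its fractional Dehn twist coefficient is $2$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:tree}, and \ref{thm:surgery}}\label{sec:proofs}

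We finish with a Burau computation, in the spirit of Lee and Vafaee's classification of L-space knots of braid index three \cite{lv}.

\begin{lemma}\label{lem:trace}
Let $w$ be a word with $a\geq1$ letters $\sigma_1$ and $b\geq1$ letters $\sigma_2^{-1}$. Then
\[\tr\mathcal B(w)=s^{-b}\sum_{j=0}^{a+b}m_js^j,\]
where $m_0=1$ and every $m_j$ is a positive integer.
\end{lemma}

\begin{proof}
Write $w$ around a circle. The trace is a sum over labelings of the $a+b$ gaps between letters by the indices $1$ and $2$. Let $S$ be the set of gaps labeled $1$. A labeling contributes exactly when two conditions hold:
\begin{itemize}
\item if the gap after a letter $\sigma_1$ is in $S$, then so is the gap before it;
\item if the gap before a letter $\sigma_2^{-1}$ is in $S$, then so is the gap after it.
\end{itemize}
Both letters occur, so these implications contain no directed cycle and define a partial order on the gaps. The allowed sets $S$ are its order ideals.

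For an allowed labeling, each letter contributes a factor $s$ if the gap after it is in $S$, and each $\sigma_2^{-1}$ contributes a further factor $s^{-1}$. The total is $s^{|S|-b}$. A finite poset has order ideals of every possible size, and just one of size zero.
\end{proof}

\begin{proposition}\label{prop:form}
Suppose $K$ is fibered and strongly quasipositive, with $c(K)=\frac1{4g-2}$ and $E_K(t)=1-t+O(t^3)$. Then $K$ is the closure of
\[\Delta^4\,\sigma_1^{a_1}\sigma_2^{-1}\cdots\sigma_1^{a_b}\sigma_2^{-1},\]
where $1\leq b\leq3$, each $a_i\geq0$, and $a=\sum a_i\geq1$. Moreover $2g=10+a-b$, and
\begin{equation}\label{eq:series}\frac{E_K(t)}{1-t}=\frac{1-(-t)^{6-b}+O(t^{7-b})}{1-t^3}.\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:nonsing} and Proposition \ref{prop:count} show that Theorem \ref{thm:axis} applies. By Section \ref{ss:braids}, the knot $K$ is the closure of $\Delta^4w$, with $w$ as in Lemma \ref{lem:trace}. By \eqref{eq:burau}, the Laurent polynomial
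\[Q=1-s^{6-b}\sum_{j=0}^{a+b}m_js^j+s^{12+a-b}\]
is a unit multiple of $(1+t+t^2)E_K(t)=1+O(t^3)$. So the lowest nonzero coefficient of $Q$ is followed by two zero coefficients.

If $b$ is $4$ or $5$ then $Q=1-s^{6-b}+\cdots$, and this fails. Suppose $b\geq6$. Then $Q$ has no terms of degree less than $6-b$. Its coefficients in the four degrees $6-b,\dots,9-b$ are negative, except possibly in degree $0$. At most one of these four vanishes, so the condition fails again.

Hence $b\leq3$. Now $Q$ is a polynomial of degree $12+a-b$ with constant term $1$, so it equals $(1+t+t^2)E_K(t)$. Comparing degrees gives the genus, and dividing by $1-t^3$ gives \eqref{eq:series}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Assume (1). Then $K$ is hyperbolic by Lemma \ref{lem:nonsing}. Substitute $\sigma_2^{-1}=\sigma_1\Delta^{-1}\sigma_1$ in the braid of Proposition \ref{prop:form}, and put $A_i=a_i+2$. The result is conjugate to
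\[\Delta^4\prod_{i=1}^b\sigma_1^{A_i}\Delta^{-1}.\]
Conjugation by $\Delta$ exchanges $\sigma_1$ and $\sigma_2$, and $\Delta^2=\sigma_2\sigma_1^2\sigma_2\sigma_1^2$ is central. Writing $\sim$ for conjugacy, we find that the braid is conjugate to
\begin{align*}
\sigma_1^{A_1}\sigma_2^{A_2}\sigma_1^{A_3}\Delta&\sim\sigma_1^{A_1+1}\sigma_2^{A_2}\sigma_1^{A_3+1}\sigma_2&&\text{if }b=3,\\
\sigma_1^{A_1}\sigma_2^{A_2}\Delta^2&\sim\sigma_1^{A_1+2}\sigma_2^{A_2+1}\sigma_1^2\sigma_2&&\text{if }b=2,\\
\sigma_1^{A_1}\Delta^3\sim\sigma_1^{A_1+2}\sigma_2\Delta^2&\sim\sigma_1^{A_1+4}\sigma_2^2\sigma_1^2\sigma_2&&\text{if }b=1.
\end{align*}
This proves (2).

Conversely, assume (2). We recall the standard description of the monodromy of a tree plumbing; compare \cite{acampo}. The fiber retracts onto the union of the $2g$ cores of the Hopf bands, which intersect according to the tree. The monodromy is conjugate to the product of the two positive multitwists given by the bipartition of the tree. By Thurston's construction \cite{thurston}, it is affine in a flat structure whose cone points lie in the complementary regions of the cores. The only such region is the boundary collar. So there are no interior singularities, there are $4g-2$ prongs at $P$, and \eqref{eq:gabai} gives $c(K)=\frac1{4g-2}$.

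Expanding the determinant formed from the Seifert matrix gives
\[E_K(t)=\sum_k M_k\,t^k(1-t)^{2g-2k},\]
where $M_k$ counts sets of $k$ disjoint edges in the tree. Our tree has $2g-1$ edges and $2g-1$ pairs of adjacent edges. Thus $M_1=2g-1$ and $M_2=\binom{2g-1}2-(2g-1)$. It follows that $E_K(t)=1-t+O(t^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $K$ satisfies (L) and $c(K)=\frac1{4g-2}$. Proposition \ref{prop:count} gives $E_K(t)=1-t+O(t^3)$, so Proposition \ref{prop:form} applies.

If $b=3$ then the coefficient of $t^3$ in \eqref{eq:series} is $2$. If $b=2$ then the coefficient of $t^4$ is $-1$. Both contradict (L). Therefore $b=1$ and $a=2g-9\geq1$. So $g\geq5$, and $K$ is the closure of
\[\Delta^4\sigma_2^{-1}\sigma_1^{2g-9}=(\sigma_1\sigma_2)^5\sigma_1^{2g-8},\]
which is $P_g$.

Conversely, the computation for $b=1$ in the previous proof shows that $P_g=K(2g-4,2,1)$. This knot is hyperbolic, so $c(P_g)=\frac1{4g-2}$ by Theorem \ref{thm:tree}.
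\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:detect}]
Knot Floer homology determines the genus, fiberedness, and the Alexander polynomial. The part of $\HFK(P_g)$ in Maslov grading $0$ lies entirely in Alexander grading $g$ \cite{os}. Hence $\tau(K)=g$, and $K$ is strongly quasipositive. So $K$ satisfies (L), which is all that the preceding proof used.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
By \eqref{eq:gabai}, we have $c(K)=1/n$, where $n\leq4g-2$ is the number of prongs at $P$. Theorem \ref{thm:main} excludes $n=4g-2$.

The value $n=4g-3$ is excluded as in \cite{ss}. In that case the Euler--Poincar\'e formula leaves exactly one interior singularity, which must be fixed. But the pseudo-Anosov monodromy of a hyperbolic L-space knot has no interior fixed points \cite{ni-fixed,gs}. Thus $n\leq4g-4$.

Write $r=p/q$ in lowest terms, with $q\geq1$. If $S^3_r(K)$ is not hyperbolic, then $r$ has distance at most two from the degeneracy slope, meaning that $|p-nq|\leq2$; see \cite{wu,ni-exc}. If $S^3_r(K)$ is elliptic then $|p-nq|\leq1$ \cite{go}. These inequalities give $r\leq4g-2$ and $r\leq4g-3$, respectively.
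\end{proof}

\end{document}
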